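# The Stefan limit of the Cahn–Hilliard and Giacomin–Lebowitz equations in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Cahn–Hilliard equation with a double-well potential and energetically well-prepared data converges, on the diffusive scale, to the two-phase Stefan problem. The result holds in every dimension and for all times. It assumes neither regularity of the free boundary nor convergence of the energy at positive times. It was previously known in dimension one. We prove the same theorem for the nonlocal Giacomin–Lebowitz equation below the critical temperature, for which the time-dependent Stefan limit had been derived only formally.

## 1. Introduction

### 1.1 The models

Let $\mathbb T=\mathbb R^d/\mathbb Z^d$, $d\ge1$, and $0<\varepsilon\le1$. Both models have the form
$$\partial_tu=\operatorname{div}j,\qquad j=M(u)\nabla h,\tag{1}$$
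where $u$ takes values in an interval $I$ and $h$ is the variational derivative of the energy $F_\varepsilon(u)=\int_{\mathbb T}e$. The potential $W$ has wells at $\pm m$.

**(CH) Cahn–Hilliard.** Here $I=\mathbb R$, $m=1$, and
$$e=\tfrac{\varepsilon^2}2|\nabla u|^2+W(u),\qquad h=W'(u)-\varepsilon^2\Delta u .$$
We assume $W\in C^2(\mathbb R)$, $W\ge0$, $W(\pm1)=0$, and $W''(s)>0$ for $|s|>1$. For some $p>2$, we assume $c|s|^{p-2}\le W''(s)\le C|s|^{p-2}$ for $|s|\ge2$. The mobility $M$ is continuous and lies between two positive constants. The standard case is $W=(1-s^2)^2/4$, $M=1$.

A solution is any weak solution with $u\in L^\infty(0,T;H^1\cap L^p)$ and $h\in L^2(0,T;H^1)$ for all $T$.

**(GL) Giacomin–Lebowitz** [8]. Here $I=[-1,1]$, $\beta>1$, and $m>0$ solves $m=\tanh\beta m$. Let $J\in C_c^\infty(B_1)$ be an even probability density and $J_\varepsilon=\varepsilon^{-d}J(\cdot/\varepsilon)$. Define $W$ by $W'(s)=\beta^{-1}\operatorname{artanh}s-s$ and $W(\pm m)=0$. Put $M(s)=\beta(1-s^2)$ and
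$$e(x)=W(u(x))+\tfrac14\int J_\varepsilon(x-y)\,(u(x)-u(y))^2\,dy,\qquad h=\beta^{-1}\operatorname{artanh}u-J_\varepsilon*u .$$
Then $j=\nabla u-\beta(1-u^2)\nabla J_\varepsilon*u$, so (1) is a semilinear parabolic equation. We exclude the trivial data $u\equiv\pm1$. The solution is then continuous in $L^2$, and for $t>0$ it is smooth with $|u|<1$.

In both models set
$$P=\{s\in I:|s|>m\},\qquad G=W1_P,\qquad \Pi(s)=\int_0^sMW''1_P .$$
Thus $P$ is the set of stable pure phases and $G$ is the convex envelope of $W$. The two-phase Stefan problem in enthalpy form is
$$\partial_tu=\Delta\Pi(u),\qquad u(0)=u_0 .\tag{2}$$
A weak solution is an $I$-valued distributional solution $u\in L^\infty(0,T;L^2)\cap C([0,T];H^{-1})$ with $\Pi(u)\in L^2(0,T;H^1)$. There is at most one, because
$$\tfrac12\tfrac d{dt}\|u_1-u_2\|_{\dot H^{-1}}^2=-\int(\Pi(u_1)-\Pi(u_2))(u_1-u_2)\le0 .$$

### 1.2 The result

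**Theorem.** *Let $d\ge1$ and let $u_\varepsilon$ solve (CH) or (GL). Assume that*
$$u_\varepsilon(0)\rightharpoonup u_0\ \text{ in }L^2,\qquad F_\varepsilon(u_\varepsilon(0))\to\int G(u_0)<\infty .\tag{3}$$
*Then (2) has a weak solution $u$, and for every $T$, as $\varepsilon\to0$:*

1. *$u_\varepsilon\to u$ in $C([0,T];H^{-1})$;*
2. *$F_\varepsilon(u_\varepsilon(t))\to\int G(u(t))$ for every $t$;*
3. *$j_\varepsilon\to\nabla\Pi(u)$ strongly in $L^2((0,T)\times\mathbb T)$;*
4. *$u_\varepsilon(t)\to u(t)$ strongly in $L^2(\{|u(t)|>m\})$ for every $t$.*

For (GL), condition (3) holds for every fixed measurable datum with $m\le|u_0|\le1$. For (CH), it holds if $u_0\in L^p$ satisfies $|u_0|\ge1$ and is mollified at a scale $\ell_\varepsilon$ with $\varepsilon\ll\ell_\varepsilon\ll1$. The initial interface can therefore be arbitrarily rough. The theorem also allows mushy regions, where $|u_0|<m$.

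Condition (3) cannot simply be dropped: data inside one metastable phase follow a different limit equation [11].

### 1.3 Previous results

- The Stefan limit was derived by formal asymptotics by Pego [12] for (CH), and by Giacomin and Lebowitz [9, Statement 1] for (GL).
- Bellettini, Bertini, Mariani and Novaga [2] proved it under (3) for (CH) with $d=1$ and $M=1$. They use the scheme of Sandier and Serfaty [14]. Their key lemma relies on the first integral of a second-order ODE, and they point out its one-dimensional nature.
- Delgadino [5] treated the mobility $M(u)=u$, again for $d=1$. He notes that the method fails for the nonlocal analogue, even in one dimension.
- Kim, Mellet and Wu [10] obtained a Stefan limit for a nonlocal aggregation–diffusion equation in all dimensions, conditionally on convergence of the energy at positive times.
- De Masi, Presutti and Tsagkarogiannis [6] constructed one-dimensional stationary solutions of (GL) that converge to solutions of the stationary Stefan problem.

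Results such as [7] let the nonconvex part of the potential vanish with $\varepsilon$. The Mullins–Sekerka limit [1] concerns a slower time scale and energies of order $\varepsilon$. These are different problems.

To my knowledge, the theorem is new for (CH) in every dimension $d\ge2$, including the quartic potential, and for (GL) in every dimension. I do not treat several coexistence intervals, which [2] allows for $d=1$. Nor do I treat mobilities that vanish at a well, as in [5, 10].

### 1.4 The method

The starting point is the idea of [6]. One regards $h$ as a slowly varying external field, and $u$ as a solution of the mean-field equation in that field. This equation is contractive near a stable phase, and the interface sits where $h$ vanishes. In [6] this is used to construct particular solutions.

We turn it into an estimate for arbitrary configurations. In a constant nonzero field, the stable phase cannot border any other state (Lemma 1). Consequently, a small local energy excess is controlled by the local dissipation (Proposition 3).

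This estimate says nothing about other microstructures, which we do not classify. Instead we combine it with the local energy balance to get a one-sided chain rule for the energy carried by the stable phase (Proposition 6). Comparison with the global energy identity then leaves no energy for anything else.

## 2. Notation

Functions on $\mathbb T$ are periodic functions on $\mathbb R^d$. The dissipation density is $b=M(u)|\nabla h|^2$. Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

A *configuration at scale $\varepsilon$* is a periodic function $u$, of any period, with the following regularity.

- In (CH): $u\in H^2_{\rm loc}$, $W'(u)\in L^2_{\rm loc}$ and $h\in H^1_{\rm loc}$.
- In (GL): $u$ is smooth and $|u|<1$.

Solutions are configurations for a.e. $t$; for (CH) see (14).

**Weights.** Let $\rho(x)=c_d\exp(-\sqrt{1+|x|^2})$ have integral one. Write
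$$\langle f\rangle=\int\rho f,\qquad \|f\|^2=\langle f^2\rangle,\qquad \rho_\ell=\ell^{-d}\rho(\cdot/\ell),\qquad \bar f=\rho_\ell*f .$$
We have $|\nabla\rho|\le\rho$, $|\nabla^2\rho|\le C\rho$ and $\rho(x+y)\le e^{|y|}\rho(x)$. Hence, for $\delta\le\frac12$,
$$\rho*\rho_\delta\le C\rho,\qquad \|J_\delta*f\|\le e^{\delta/2}\|f\| .\tag{4}$$
Being log-concave, $\rho$ satisfies the Poincaré inequality [3]
$$\|f-\langle f\rangle\|\le C\|\nabla f\| .\tag{5}$$

**The reduced field.** In (CH) put $k=h$, $g=W'$ and $\sigma(s,v)=M(s)$; the argument $v$ is then irrelevant. In (GL) put $k=\tanh\beta h$ and
$$\Theta(k,v)=\frac{k+\tanh\beta v}{1+k\tanh\beta v},\qquad g(s)=\Theta(s,-s),\qquad \sigma(s,v)=(\cosh\beta v-s\sinh\beta v)^2 .$$
Thus $g=\tanh(\beta W')$ on $(-1,1)$. On $[-1,1]^2$, the function $\Theta$ is smooth and nondecreasing in $v$, and $\partial_k\Theta\ge c>0$. Moreover
$$u=\Theta(k,J_\varepsilon*u),\qquad k=\Theta(u,-J_\varepsilon*u).\tag{6}$$
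In both models $\sigma$ lies between two positive constants, and
$$j=\sigma(u,J_\varepsilon*u)\nabla k,\qquad |j|^2+|\nabla k|^2\le Cb,\qquad \sigma(s,s)g'(s)=\Pi'(s)>0\ \text{ on }P .\tag{7}$$

Neighbourhoods and supports in $P$ are taken relative to $I$. In (GL), compact subsets of $P$ may thus contain $\pm1$.

**Elementary bounds.** Let $K\subset P$ be compact and $a\in K$, with $|a|<1$ in (GL). Put $W^a(s)=W(s)-W(a)-W'(a)(s-a)$. Then, with constants depending on $K$,
$$W^a(s)\ge c(s-a)^2\qquad(s\in I).\tag{8}$$
Indeed $W\ge G$, the function $G$ is convex and uniformly convex near $K$, and in (CH) $W$ grows like $|s|^p$. In (CH) there is also $r>0$ such that
$$|W'(s)-W'(a)|\le C\big(|s-a|+W^a(s)\big),\qquad (W'(s)-W'(a))(s-a)\ge cW^a(s)-C1_{\{|s-a|>r\}} .\tag{9}$$
These are checked separately for $s$ near $a$, for bounded $s$, and for large $|s|$.

## 3. Rigidity of the stable phase

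In Lemmas 1 and 2 we take $\varepsilon=1$.

**Lemma 1.** *Let $K\subset P$ be compact. There is $\kappa_0>0$ with the following property. Let $a\in K$, and let $U:\mathbb R^d\to I$ satisfy*

- *in (CH): $-\Delta U+W'(U)=W'(a)$ and $\langle|\nabla U|^2+|U|^p\rangle<\infty$;*
- *in (GL): $U=\Theta(g(a),J*U)$.*

*If $\|U-a\|^2\le\kappa_0$, then $U\equiv a$.*

*Proof.* We slide a variational barrier, a classical device (see [4]). The hypotheses on the models are invariant under $s\mapsto-s$, so we may assume $K\subset(m,\infty)$. In (GL) the case $a=1$ is trivial, and we exclude it.

*Bounds.* In (CH), test the equation with $\rho\,(U-L)_+$. This gives
$$\langle(W'(U)-W'(a))(U-L)_+\rangle\le C\|(U-L)_+\|^2 .$$
Since $p>2$, this forces $U\le L$ for a large $L=L(K)$. Similarly $U\ge-L$. By elliptic regularity, $U\in C^2$ and $|\nabla U|\le C(K)$. In (GL) the gradient bound is immediate.

Take limits of translates of $U$ along maximizing and minimizing sequences. In both models this yields
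$$W'(\sup U)\le W'(a)\le W'(\inf U).$$
Hence $\sup U\le a$ and $\inf U>-m$. It suffices to prove $\inf U>m$, since the second inequality then gives $\inf U\ge a$.

*The barrier.* Fix $a_1\in(m,\min K)$. Minimize
$$\int_{\mathbb R^d}\big[e(V)-W'(a_1)(V+m)\big]$$
over functions $V:\mathbb R^d\to[-m,a_1]$ that equal $-m$ outside $B_R$. A minimizer exists by the direct method. In (GL), this uses that the functional is a convex local term minus a compact quadratic form.

A competitor equal to $a_1$ on $B_{R-1}$ gives a value at most
$$|B_R|\big(W(a_1)-W'(a_1)(a_1+m)\big)+CR^{d-1}.$$
Any $V\le m$ gives at least $-2mW'(a_1)|B_R|$. Strict convexity on $[m,a_1]$ gives $W(a_1)<W'(a_1)(a_1-m)$. We can therefore fix $R$ so large that the minimizer $V$ has $\operatorname{ess\,sup}V>m$.

For the field $W'(a_1)$, the constant $-m$ is a subsolution and the constant $a_1$ is a solution. In (CH), truncation therefore shows that the constraint is inactive. So $V$ is continuous and solves $-\Delta V+W'(V)=W'(a_1)$ classically in $B_R$. In (GL) we have
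$$V\le\Theta(g(a_1),J*V)\quad\text{a.e. in }\mathbb R^d .$$
This follows from downward variations where $V>-m$, and from $\Theta(0,-m)=-m$ where $V=-m$.

*Sliding.* The set $Y=\{y:U(\cdot+y)\ge V\text{ a.e.}\}$ is closed. If $\kappa_0$ is small, the gradient bound gives $U\ge a_1$ on $B_R$, so $0\in Y$. We claim that $\operatorname{ess\,inf}\,(U(\cdot+y)-V)>0$ for every $y\in Y$.

In (CH), the difference is at least $\inf U+m>0$ outside $B_R$. A zero inside $B_R$ would give $W'(a)\le W'(a_1)$, which is false. In (GL),
$$U(\cdot+y)\ge\Theta(g(a),J*V)\ge V+c\,(g(a)-g(a_1)).$$
This proves the claim. Since $U$ is Lipschitz, $Y$ is open. Hence $Y=\mathbb R^d$, and $\inf U\ge\operatorname{ess\,sup}V>m$. ∎

**Lemma 2.** *For $0<\kappa\le\kappa_0/2$ there is $\eta>0$ such that, for every $a\in K$ and every configuration $U$ at scale 1 with reduced field $k$,*
$$\kappa\le\|U-a\|^2\le2\kappa\quad\Longrightarrow\quad\|k-g(a)\|^2\ge4\eta .$$

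*Proof.* Otherwise there are $a_n\to a$ in $K$ and configurations $U_n$ with $\kappa\le\|U_n-a_n\|^2\le2\kappa$ and $\|k_n-g(a)\|\to0$.

In (CH), testing $-\Delta U_n+W'(U_n)=k_n$ with $\rho U_n$ bounds $\langle|\nabla U_n|^2+|U_n|^p\rangle$. By Rellich's theorem and $p>2$, a subsequence satisfies $U_n\to U$ in $L^2(\rho)$ and $W'(U_n)\to W'(U)$ in $L^1(\rho)$.

In (GL), let $U$ be a weak-$*$ subsequential limit. Then $J*U_n\to J*U$ pointwise, and (6) gives $U_n\to U$ in $L^2(\rho)$.

In both cases $U$ satisfies the hypotheses of Lemma 1 and $\|U-a\|^2\ge\kappa$. This is a contradiction. ∎

Define the energy excess at scale $\ell$ by $D_\ell=\bar e-G(\bar u)$. It is nonnegative by Jensen's inequality.

**Proposition 3.** *Let $K\subset P$ be compact. There are $c_0\in(0,\frac12)$ and $C$ such that the following holds for every configuration at scale $\varepsilon\le c_0\ell$. At every point where $\bar u\in K$ and $D_\ell\le c_0$,*
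$$\ell^2|\nabla\bar u|^2+D_\ell^4\le C\ell^2\,\bar b .$$

*Proof.* Translate the point to $0$ and rescale so that $\ell=1$. The configuration now has scale $\delta=\varepsilon/\ell\le c_0$. Put
$$a=\langle u\rangle,\qquad \mathcal D=\langle e\rangle-W(a),\qquad \mathcal B=\langle b\rangle .$$
Since $|\nabla\bar u(0)|\le\|u-a\|$, it suffices to prove
$$\|u-a\|^2+\mathcal D^4\le C\mathcal B .\tag{10}$$
By (8), $\|u-a\|^2\le C\langle W^a(u)\rangle\le C\mathcal D\le Cc_0$. So (10) holds if $\mathcal B\ge c_0$, and we assume $\mathcal B\le c_0$.

Let $K'$ be a compact neighbourhood of $K$ in $P$. We choose, in this order: a small $\kappa$ depending on $K'$ (in Step 3); the number $\eta$ of Lemma 2 for $K'$ and $\kappa$; and a small $c_0$. Constants $C$ do not depend on $c_0$. Constants $C_1$ depend on neither $c_0$ nor $\kappa$.

*Step 1: the mean field.* We claim that $|\langle k\rangle-g(a)|\le C\sqrt{c_0}$. In (GL) this follows from (4) and (6). In (CH) it follows from (9) and
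$$\langle k\rangle=\langle W'(u)\rangle-\delta^2\int(u-a)\Delta\rho .$$
For small $c_0$ there is therefore $a'\in K'$ with $g(a')=\langle k\rangle$ and $|a'-a|\le C\sqrt{c_0}$. By (5) and (7),
$$\|k-g(a')\|^2\le C_1\mathcal B,\qquad \|u-a'\|^2\le Cc_0 .\tag{11}$$

*Step 2: the set where $u$ is not microscopically close to $a'$ is small.* Put
$$\alpha=\rho_\delta*(u-a')^2,\qquad \xi=\rho_\delta*k-g(a'),\qquad \mu=\rho_\delta*|\nabla k|^2 .$$
Then $|\nabla\alpha|\le\alpha/\delta$ and $|\nabla\xi|^2\le\mu$. Inequality (5) at scale $\delta$ gives
$$\rho_\delta*(k-g(a'))^2\le\xi^2+C\delta^2\mu .$$
Apply Lemma 2 to $u(y+\delta\,\cdot)$. It shows that $\delta^{-2}\le C\mu(y)$ at every point $y$ where $\kappa\le\alpha\le2\kappa$ and $\xi^2\le2\eta$. Consequently the function
$$w=\chi(\alpha/\kappa)\,\chi(\xi^2/\eta)$$
satisfies $|\nabla w|^2\le C\mu$ everywhere. By (4), $\|\nabla w\|^2\le C\mathcal B$.

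Also $1-w\le\alpha/\kappa+\xi^2/\eta$. So (4) and (11) give $\langle1-w\rangle\le Cc_0\le\frac12$. Since $w=0$ on $\{\alpha\ge2\kappa\}$, inequality (5) yields
$$\langle1_{\{\alpha\ge2\kappa\}}\rangle\le4\|w-\langle w\rangle\|^2\le C\mathcal B .\tag{12}$$

*Step 3 for (GL).* We have $\Theta(g(a'),a')=a'$ and $\partial_v\Theta(g(a'),a')=\beta(1-a'^2)\le\beta(1-m^2)<1$. Hence there are $r>0$ and $\lambda<1$ with
$$|\Theta(g(a'),v)-a'|\le\lambda|v-a'|\qquad\text{for }|v-a'|\le r .$$
Since $J\le C_1\rho$, we have $|J_\delta*u-a'|^2\le C_1\alpha$. Choose $\kappa$ with $2C_1\kappa\le r^2$. Then (6) gives
$$|u-a'|\le\lambda|J_\delta*(u-a')|+C|k-g(a')|+2\cdot1_{\{\alpha\ge2\kappa\}} .$$
Choose $c_0$ with $\lambda e^{c_0/2}\le(1+\lambda)/2$. Then (4), (11) and (12) give $\|u-a\|^2\le\|u-a'\|^2\le C\mathcal B$.

Finally, $W$ is $\frac12$-Hölder on $[-1,1]$, and the nonlocal part of $\langle e\rangle$ is at most $C\|u-a\|^2$. Thus $\mathcal D\le C\|u-a\|^{1/2}$, and (10) follows.

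*Step 3 for (CH).* Put
$$X=\big\langle\tfrac{\delta^2}2|\nabla u|^2+W^{a'}(u)\big\rangle=\mathcal D+W^{a'}(a)\ge\mathcal D .$$
Test $-\delta^2\Delta u+W'(u)-W'(a')=k-g(a')$ with $\rho\,(u-a')$. By (8), (9) and (11),
$$X\le C_1\big(\sqrt{\mathcal BX}+\delta^2X+\langle1_{\{|u-a'|>r\}}\rangle\big).$$

Tile $\mathbb R^d$ by cubes of side $\delta$. On a cube that meets $\{\alpha<2\kappa\}$, the mean of $(u-a')^2$ is at most $C_1\kappa$. On each such cube, after rescaling, apply to $f=u-a'$ the Gagliardo–Nirenberg inequality on the unit cube:
$$|\{|f|>r\}|\le r^{-2-4/d}\int|f|^{2+4/d}\le C_1\|f\|_{L^2}^{4/d}\|f\|_{H^1}^2 .$$
The weight $\rho$ is comparable to a constant on each cube. Summing, and using (12) for the remaining cubes, we get
$$\langle1_{\{|u-a'|>r\}}\rangle\le C_1\kappa^{2/d}X+C\mathcal B .$$
For small $\kappa$ and $c_0$ we conclude that $X\le C\mathcal B$. This gives (10). ∎

## 4. The local energy balance

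From now on $u_\varepsilon$ is as in the theorem and $T$ is fixed. Write $Q_t=(0,t)\times\mathbb T$ and $Q=Q_T$. Constants may depend on $T$ and on the bound for the initial energies.

**Lemma 4.** *For every $t$,*
$$F_\varepsilon(u_\varepsilon(t))+\int_{Q_t}b_\varepsilon=F_\varepsilon(u_\varepsilon(0)).\tag{13}$$
*Moreover there are functions $A_\varepsilon\ge0$ with the following properties.*

*(a) For smooth $\varphi>0$ on $\mathbb T$, the map $t\mapsto\int\varphi e_\varepsilon$ is absolutely continuous, and*
$$\Big|\frac d{dt}\int\varphi e_\varepsilon+\int\varphi b_\varepsilon\Big|\le\int A_\varepsilon\sqrt{b_\varepsilon}\,|\nabla\varphi|+C\varepsilon\|\nabla^2\varphi\|_\infty\Big(1+\int b_\varepsilon\Big).$$

*(b) $A_\varepsilon$ is bounded in $L^\gamma(Q)$ for some $\gamma>2$.*

*(c) For $\ell\ge\varepsilon$, we have $\overline{A_\varepsilon^2}\le C(1+\bar e_\varepsilon^{\,2}+\ell^2\bar b_\varepsilon)$.*

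*Proof.* We omit the index $\varepsilon$.

In (CH), $G'$ is nondecreasing and $-\varepsilon^2\Delta u+G'(u)=h+O(1)$. Test with truncations of $|G'(u)|^{\gamma-2}G'(u)$ and apply the Calderón–Zygmund inequality. For $2\le\gamma<\infty$ this gives
$$\|W'(u)\|_{L^\gamma(\mathbb T)}+\varepsilon^2\|\nabla^2u\|_{L^\gamma(\mathbb T)}\le C_\gamma\big(1+\|h\|_{L^\gamma(\mathbb T)}\big).\tag{14}$$

The variational derivative of $\int\varphi e$ is $\varphi h+R_\varphi$. In (CH), $R_\varphi=-\varepsilon^2\nabla\varphi\cdot\nabla u$. In (GL),
$$R_\varphi(x)=\tfrac12\int J_\varepsilon(x-y)(\varphi(y)-\varphi(x))(u(x)-u(y))\,dy .$$
Hence
$$\frac d{dt}\int\varphi e+\int\varphi b=-\int j\cdot(h\nabla\varphi+\nabla R_\varphi).\tag{15}$$
In (GL) this is a classical computation for $t>0$, and $\int\varphi e$ is continuous at $t=0$.

In (CH) it follows from the standard chain rule (see [13]). That rule concerns a convex, lower semicontinuous, coercive functional $\mathcal F$ on $L^2$. If $u\in L^2_tH^1\cap H^1_tH^{-1}$, $\zeta\in L^2_tH^1$ and $\zeta\in\partial\mathcal F(u)$ a.e., then $\mathcal F(u)$ is absolutely continuous, with derivative the pairing of $\partial_tu$ and $\zeta$. We apply it to $\int\varphi(e+\Lambda u^2)$ with $\Lambda$ large. Here $R_\varphi\in L^2_tH^1$ by (14).

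Taking $\varphi=1$ in (15) gives (13).

*Model (GL).* Since $\sqrt{1-s^2}\operatorname{artanh}s$ is bounded, $|hj|\le C\sqrt b$. We also have $|\nabla u|\le|j|+C/\varepsilon$. Since $J$ is even, $|J_\varepsilon*\varphi-\varphi|\le C\varepsilon^2\|\nabla^2\varphi\|_\infty$. Differentiating $R_\varphi$ now gives
$$|\nabla R_\varphi|\le C|\nabla\varphi|+C\varepsilon\|\nabla^2\varphi\|_\infty(1+|j|).$$
So (a)–(c) hold with a constant $A$.

*Model (CH).* By (13) and (15), (a) holds with $A=C(|h|+\varepsilon^2|\nabla^2u|)$.

By (13), $h=W'(u)-\varepsilon\operatorname{div}(\varepsilon\nabla u)$ is bounded in $L^\infty(0,T;H^{-d})$ and in $L^2(0,T;H^1)$. By interpolation it is bounded in $L^\gamma(0,T;H^{1/2})\subset L^\gamma(Q)$, where $\gamma=2+\frac2{2d+1}$. With (14), this proves (b).

For (c), note that $|\bar h|\le\overline{|W'(u)|}+\varepsilon^2\ell^{-1}\overline{|\nabla u|}\le C(1+\bar e)$. By (5),
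$$\overline{h^2}\le C(1+\bar e^{\,2}+\ell^2\bar b).$$
Test $-\varepsilon^2\Delta u+G'(u)=h+O(1)$ with $\rho_\ell(x-\cdot)$ times truncations of $G'(u)$. This bounds $\overline{G'(u)^2}$, and hence $\varepsilon^4\overline{(\Delta u)^2}$, by $C(1+\bar e+\overline{h^2})$. Finally, two integrations by parts give
$$\overline{|\nabla^2u|^2}\le C\,\overline{(\Delta u)^2}+C\ell^{-2}\,\overline{|\nabla u|^2}.$$
Together these prove (c). ∎

## 5. A chain rule for the stable phase

Put $q_\varepsilon=\sqrt{M(u_\varepsilon)}\,\nabla h_\varepsilon$, so that $|q_\varepsilon|^2=b_\varepsilon$. Every sequence $\varepsilon\to0$ has a subsequence with the following four properties.

- $u_\varepsilon\to u$ in $C([0,T];H^{-1})$, and weakly in $L^2$ for every $t$. This follows from (1), (13) and the Arzelà–Ascoli theorem.
- $j_\varepsilon\rightharpoonup j$ and $q_\varepsilon\rightharpoonup q$ in $L^2(Q)$, and $k_\varepsilon\rightharpoonup k$ in $L^2(0,T;H^1)$. In particular $\partial_tu=\operatorname{div}j$.
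- For every $t$, the measures $e_\varepsilon(t)\,dx$ converge weakly to a measure $e(t)$. This follows from Helly's theorem, since Lemma 4 bounds the variation of $t\mapsto\int\varphi e_\varepsilon$.
- There are sets $E_\varepsilon\subset Q$ with $|E_\varepsilon|\to0$ such that $b'_\varepsilon=b_\varepsilon1_{Q\setminus E_\varepsilon}$ is equi-integrable.

The last property is the subsequence splitting lemma. To obtain it, arrange that $\int b_\varepsilon1_{\{b_\varepsilon\le n\}}$ converges for every integer $n$. Then take $E_\varepsilon=\{b_\varepsilon>n_\varepsilon\}$ with $n_\varepsilon\to\infty$ slowly enough.

Symbols without the index $\varepsilon$ now refer to these limits. By convexity, $e(t)\ge G(u(t))\,dx$. By (3), equality holds at $t=0$.

Let $D(t,\cdot)\ge0$ be the density of the absolutely continuous part of $e(t)-G(u(t))\,dx$. For every $t$, Lebesgue's differentiation theorem gives
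$$(\bar u,\bar e)\to(u,\,G(u)+D)\quad\text{a.e. in }\mathbb T\text{ as }\ell\to0 .\tag{16}$$
In particular $D$ can be taken jointly measurable. Define the *stable set*
$$S=\{(t,x):u\in P,\ D=0\},$$
and let $S_t$ be its time sections.

**Lemma 5.** *For every $t$, $u_\varepsilon(t)\to u(t)$ in $L^2(S_t)$. Almost everywhere on $S$,*
$$k=g(u),\qquad j=\sigma(u,u)\nabla k=\sqrt{M(u)}\,q .$$

*Proof.* Let $\nu_x$ be a Young measure generated by a subsequence of $u_\varepsilon(t)$. For a.e. $x\in S_t$ it has barycentre $a=u(t,x)$ and satisfies $\int W\,d\nu_x\le W(a)$. By (8), $\nu_x=\delta_a$. If $a=\pm1$ in (GL), this is automatic.

So $u_\varepsilon(t)\to u(t)$ in measure on $S_t$. The $L^p$ bound in (CH), or the $L^\infty$ bound in (GL), upgrades this to $L^2(S_t)$. Dominated convergence then gives convergence in $L^2(S)$.

In (CH), by (14), $W'(u_\varepsilon)$ is bounded in $L^2(Q)$ and $\varepsilon^2\Delta u_\varepsilon\rightharpoonup0$ in $L^2(Q)$. Thus $k=W'(u)$ on $S$.

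In (GL), $J_\varepsilon*(u_\varepsilon1_S)\to u1_S$ in $L^2(Q)$. Also $|J_\varepsilon*(u_\varepsilon1_{S^c})|\le J_\varepsilon*1_{S^c}$, which tends to $0$ in $L^2(S)$. Thus $J_\varepsilon*u_\varepsilon\to u$ in $L^2(S)$, and (6) gives $k=g(u)$ on $S$.

Finally, $j_\varepsilon=\sigma(u_\varepsilon,J_\varepsilon*u_\varepsilon)\nabla k_\varepsilon=\sqrt{M(u_\varepsilon)}\,q_\varepsilon$. The coefficients are bounded and converge in measure on $S$, so we can pass to the weak limit there. ∎

**Proposition 6.** *Let $\psi\in C^1_c(P)$ and $0\le\Psi\in C_c^2(P)$, both extended by zero to $I$. Then $\psi(u)1_S\in L^2(0,T;H^1)$ and*
$$\nabla\big(\psi(u)1_S\big)=\frac{\psi'(u)}{\Pi'(u)}\,j\,1_S .\tag{17}$$
*Moreover, for every $t\in[0,T]$,*
$$\int\Psi(u_0)\le\int\Psi(u(t))+\int_{S\cap Q_t}\frac{\Psi''(u)}{\Pi'(u)}|j|^2 .\tag{18}$$

*Proof.* Let $K$ be a compact neighbourhood in $P$ of both supports, and let $c_0$ be given by Proposition 3. Choose a smooth $\tilde G$ with $|\tilde G-G|\le c_0/8$ on $K$, and put
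$$\theta(s,z)=\chi\big(3(z-\tilde G(s))/c_0\big),\qquad \Phi(s,z)=\Psi(s)\theta(s,z).$$
For $s\in K$ we have $\theta=1$ if $z-G(s)\le c_0/8$, and $\theta=0$ if $z-G(s)\ge7c_0/8$. Note that $\partial_z\Phi\le0$. We always let $\varepsilon\to0$ first and $\ell\to0$ second.

*Step 1: uniform bounds.* For $\varepsilon\le c_0\ell$, define the transition set
$$Z=\{(t,x)\in Q:\ \bar u_\varepsilon\in K,\ \ c_0/8\le\bar e_\varepsilon-G(\bar u_\varepsilon)\le c_0\}.$$
On $Z$ we have $\bar e_\varepsilon\le C$, and $1\le C\ell^2\bar b_\varepsilon$ by Proposition 3. Lemma 4(c) and (13) give
$$|Z|+\int_Z\overline{A_\varepsilon^2}\le C\ell^2 .\tag{19}$$
On $Z$ we also have $|\nabla\bar e_\varepsilon|^2\le\ell^{-2}\bar e_\varepsilon^{\,2}\le C\bar b_\varepsilon$.

Let $N(s,z)$ be either $\psi\theta$ or $\partial_s\Phi$. Evaluated at $(\bar u_\varepsilon,\bar e_\varepsilon)$, the derivative $\partial_zN$ vanishes off $Z$. The derivative $\partial_sN$ vanishes wherever the hypotheses of Proposition 3 fail. Therefore
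$$|\nabla[N(\bar u_\varepsilon,\bar e_\varepsilon)]|^2\le C\bar b_\varepsilon .$$
For fixed $\ell$, the functions $\bar u_\varepsilon$, $\bar e_\varepsilon$ and their gradients converge pointwise and boundedly. So $N(\bar u_\varepsilon,\bar e_\varepsilon)\to N(\bar u,\bar e)$ strongly in $L^2(0,T;H^1)$. The limit is bounded in that space uniformly in $\ell$.

*Step 2: proof of (17).* Let $f(s,z)=(z-G(s))^4$ if $s\in\operatorname{int}K$ and $z-G(s)<c_0$, and $f=0$ otherwise. This function is lower semicontinuous. By Proposition 3, $\int_Qf(\bar u_\varepsilon,\bar e_\varepsilon)\le C\ell^2$.

Apply Fatou's lemma twice and use (16). We find that a.e. on $\{u\in\operatorname{int}K\}$, either $D=0$ or $D\ge c_0$. Hence, as $\ell\to0$,
$$(\psi\theta)(\bar u,\bar e)\to\psi(u)1_S,\qquad \partial_s\Phi(\bar u,\bar e)\to\Psi'(u)1_S\tag{20}$$
almost everywhere. By Step 1, the convergence is also weak in $L^2(0,T;H^1)$.

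The function $\hat\psi=\psi\circ(g|_P)^{-1}$, extended by zero, is $C^1$ and Lipschitz. By Lemma 5, $\psi(u)1_S$ equals $\hat\psi(k)$ on $S$. It equals $0$ off $S$. Two Sobolev functions have the same gradient a.e. on the set where they agree. Thus
$$\nabla(\psi(u)1_S)=\frac{\psi'(u)}{g'(u)}\,\nabla k\;1_S .$$
By Lemma 5 and (7), this is (17).

*Step 3: proof of (18).* Apply Lemma 4(a) with $\varphi$ the periodization of $\rho_\ell(x-\cdot)$, and drop the dissipation term. This gives
$$\partial_t\bar e_\varepsilon\le\ell^{-1}\,\overline{A_\varepsilon\sqrt{b_\varepsilon}}+C_\ell\,\varepsilon\Big(1+\int b_\varepsilon\Big).$$
We also have $\partial_t\bar u_\varepsilon=\operatorname{div}\bar j_\varepsilon$ and $-C1_Z\le\partial_z\Phi(\bar u_\varepsilon,\bar e_\varepsilon)\le0$. Differentiating $\int\Phi(\bar u_\varepsilon,\bar e_\varepsilon)$ in time therefore gives
$$\int\Phi(\bar u_\varepsilon,\bar e_\varepsilon)(0)\le\int\Psi(\bar u_\varepsilon(t))+\int_{Q_t}\bar j_\varepsilon\cdot\nabla[\partial_s\Phi(\bar u_\varepsilon,\bar e_\varepsilon)]+\frac C\ell\int_Z\overline{A_\varepsilon\sqrt{b_\varepsilon}}+C_\ell\,\varepsilon .\tag{21}$$

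We show that the energy flux through $Z$ vanishes in the limit. Let
$$\omega(\tau)=\sup_\varepsilon\ \sup_{|E|\le\tau}\int_Eb'_\varepsilon ,$$
so that $\omega(\tau)\to0$ as $\tau\to0$. The integral $\int_Z\overline{b'_\varepsilon}$ is an average of integrals of $b'_\varepsilon$ over translates of $Z$. It is therefore at most $\omega(|Z|)$. By the Cauchy–Schwarz inequality, (19) and Lemma 4(b),
$$\begin{aligned}\frac1\ell\int_Z\overline{A_\varepsilon\sqrt{b_\varepsilon}}&\le\Big(\frac1{\ell^2}\int_Z\overline{A_\varepsilon^2}\Big)^{1/2}\Big(\int_Z\overline{b'_\varepsilon}\Big)^{1/2}+\frac1\ell\int_{E_\varepsilon}A_\varepsilon\sqrt{b_\varepsilon}\\&\le C\,\omega(C\ell^2)^{1/2}+C\ell^{-1}|E_\varepsilon|^{1/2-1/\gamma}.\end{aligned}$$

Let $\varepsilon\to0$ in (21), using $\bar j_\varepsilon\rightharpoonup\bar j$ and the strong convergence from Step 1. We obtain
$$\int\Phi\big(\overline{u_0},\overline{G(u_0)}\big)\le\int\Psi(\bar u(t))+\int_{Q_t}\bar j\cdot\nabla[\partial_s\Phi(\bar u,\bar e)]+C\,\omega(C\ell^2)^{1/2}.$$
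Now let $\ell\to0$. The left side tends to $\int\Psi(u_0)$, and $\bar j\to j$ strongly in $L^2(Q)$. Using (20), and (17) with $\psi=\Psi'$, we get (18). ∎

## 6. Proof of the theorem

We first let $\Psi$ tend to $G$ in (18). Let $P^\circ$ be the interior of $P$ in $\mathbb R$. Choose $\chi_n\in C_c(P^\circ)$ with $0\le\chi_n\uparrow1$ on $P^\circ$. Define $G_n$ by $G_n''=\chi_nW''$ and $G_n=0$ on $[-m,m]$. For $n\ge2$ put
$$\Psi_n(s)=G_n(s)\,\chi(|s|/n).$$
Then $\Psi_n\in C^2_c(P)$, $0\le\Psi_n\le G$, and $\Psi_n\to G$ pointwise on $I$.

On $P^\circ$ the ratio $M\Psi_n''/\Pi'=\Psi_n''/W''$ tends to $1$. It is bounded uniformly in $n$: in (CH) this follows from the two-sided growth bound on $W''$, and in (GL) the ratio equals $\chi_n$. At $s=\pm1$ in (GL), we have $M\Psi_n''/\Pi'=0$.

Since $|j|^2=M(u)|q|^2$ on $S$, dominated convergence in (18) gives
$$\int G(u_0)\le\int G(u(t))+\int_{Q_t}|q|^21_S .$$
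On the other hand, (3) and (13) give
$$\int G(u_0)=e(t)(\mathbb T)+\lim_{\varepsilon\to0}\int_{Q_t}|q_\varepsilon|^2 .$$
We compare the two, as in [14]:
$$\Big[e(t)(\mathbb T)-\int G(u(t))\Big]+\Big[\lim_{\varepsilon\to0}\int_{Q_t}|q_\varepsilon|^2-\int_{Q_t}|q|^21_S\Big]\le0 .$$
Both brackets are nonnegative, so both vanish for every $t$.

The first bracket gives $e(t)=G(u(t))\,dx$, which is assertion 2. It also gives $S_t=\{|u(t)|>m\}$ up to a null set, so assertion 4 follows from Lemma 5.

The second bracket gives $q=0$ off $S$ and $q_\varepsilon\to q$ strongly in $L^2(Q)$. The factor $\sqrt{M(u_\varepsilon)}$ is bounded and converges in measure on $S$. Hence $j_\varepsilon\to j$ strongly in $L^2(Q)$, and $j=0$ off $S$.

It remains to identify $j$. Choose $\zeta_n\in C_c^1(\mathbb R\setminus\{0\})$ with $|\zeta_n'|\le C$ and $\zeta_n(y)=y$ for $1/n\le|y|\le n$. Then $\zeta_n\circ\Pi\in C^1_c(P)$. Since $S=\{u\in P\}$ up to a null set, (17) gives
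$$\nabla[\zeta_n(\Pi(u))]=\zeta_n'(\Pi(u))\,j .$$
We have $\Pi(u)\in L^\infty(0,T;L^1)$, because $|\Pi|\le C(1+G)$. Letting $n\to\infty$ gives $\nabla\Pi(u)=j1_S=j$.

Thus $\Pi(u)\in L^2(0,T;H^1)$, and $u$ is a weak solution of (2). This proves assertions 1 and 3 along the subsequence. The weak solution is unique, so all four assertions hold for the whole family $\varepsilon\to0$. ∎
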